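\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ups}{\Upsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Exact norms of powers]{Exact $L^p$ norms of high powers of the Beurling--Ahlfors transform for every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

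\begin{abstract}
Let $S$ be the Beurling--Ahlfors transform, the Fourier multiplier with the homogeneous unimodular symbol $\bar\xi/\xi$. We prove that there is an absolute constant $n_0$ such that
\[\|S^n\|_{L^p\to L^p}=\prod_{j=0}^{n-1}\frac{j+1-1/p^*}{j+1/p^*},\qquad p^*=\max\Big\{p,\frac p{p-1}\Big\},\]
for all $n\ge n_0$ and all $1<p<\infty$. This confirms the conjecture of Dragi\v{c}evi\'c, Petermichl and Volberg, in the whole range of exponents, for all but finitely many powers.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $m$ be a smooth unimodular function on $\R^d\setminus\{0\}$, homogeneous of degree $0$. The Fourier multiplier $T_m$ is unitary on $L^2$ and bounded on $L^p$ for $1<p<\infty$. Maz'ya \cite[\S4.2]{Mazya} asked how fast the norms of the powers $T_m^n$ grow when $m=e^{i\Phi}$. Bulj and Kova\v{c} \cite{BK} and Stolyarov \cite{Sto} proved the bound $O(n^{d|1/p-1/2|})$ and showed that its exponent is optimal. Bulj \cite{Bulj} then showed that this order is attained by every nonconstant $\Phi$ if $d=2$ and by a generic $\Phi$ if $d\ge3$.

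These results determine the norms up to a multiplicative constant. We are concerned with the norms themselves, in the model case of the theory. This is the Beurling--Ahlfors transform $S$ on $\R^2=\C$, with symbol $\bar\xi/\xi$. It is the square of the complex Riesz transform. Iwaniec and Martin \cite{IM} bounded a wide class of singular integrals by the norms of powers of the latter, and pointed out that these norms were unknown. Put $p^*:=\max\{p,p/(p-1)\}$ and
\[\gamma_n(p):=\frac{\Gamma(1/p^*)\,\Gamma(n+1-1/p^*)}{\Gamma(1-1/p^*)\,\Gamma(n+1/p^*)}=\prod_{j=0}^{n-1}\frac{j+1-1/p^*}{j+1/p^*}.\]

\begin{theorem}[\cite{DPV,Dra} and \cite{Iw26}]\label{thm:known}
Let $1<p<\infty$.
\begin{enumerate}[(a)]
\item There is an absolute constant $C$ such that $\gamma_n(p)\le\|S^n\|_{L^p\to L^p}\le C\gamma_n(p)$ for all $n\ge1$.
\item $\|S\|_{L^p\to L^p}=\gamma_1(p)=p^*-1$.
\end{enumerate}
\end{theorem}

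Dragi\v{c}evi\'c, Petermichl and Volberg \cite[p.~508]{DPV} conjectured that the lower bound in (a) is always an equality; see also \cite[Conjecture~1.2]{Dra} and \cite{CDK}. The case $n=1$ is Iwaniec's conjecture from 1982 \cite{Iw82}, which was proved only recently and is part (b). Iterating (b) gives the exponential bound $(p^*-1)^n$, so it does not settle any other power. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for all integers $n\ge n_0$ and all $p\in(1,\infty)$,
\[\|S^n\|_{L^p(\C)\to L^p(\C)}=\gamma_n(p).\]
\end{theorem}

In particular, $n^{-2|1/p-1/2|}\|S^n\|_{L^p\to L^p}$ tends to $\Gamma(1/p^*)/\Gamma(1-1/p^*)$. The threshold $n_0$ does not depend on $p$, but it comes from compactness arguments and we have no numerical value for it. The conjecture remains open for $2\le n<n_0$.

We deduce Theorem~\ref{thm:main} from a sharp inequality of weak type. It involves two explicit functions $\Theta$ and $\Ups$, depending on $n$ and $p$ and defined in \eqref{eq:UT} below. The first is bounded and the second grows linearly.

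\begin{theorem}\label{thm:weak}
There is an absolute constant $n_0$ such that, for $n\ge n_0$, $1<p<2$ and every bounded compactly supported $h\colon\C\to\C$,
\[\frac1{n^2}\int_\C\Theta(n|S^nh|)\le\int_\C\Ups(|h|).\]
\end{theorem}

\subsection{Notation}
We use $\widehat f(\xi)=\int f(y)e^{-2\pi i\xi\cdot y}dy$. Radial functions of $y$ are written as functions of $r=\pi|y|^2$, and radial functions of $\xi$ as functions of $\rho=\pi|\xi|^2$. Lebesgue measure then becomes $dr$ or $d\rho$. Throughout,
\[b:=1/p,\qquad a:=1-b\in(0,\tfrac12],\]
and $n\ge65$ is an integer or $n=\infty$. The value $a=\frac12$ is allowed only if $n=\infty$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $a$ and $n$, and other dependencies are shown by subscripts. For finite $n$ we write $T:=(-1)^nS^n$, and $D(y,s)$ is the closed disc with center $y$ and area $n^2/s$.

\section{Idea of the proof and preliminaries}

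The analysis in \cite{Bulj} rests on the fact that a high power of a multiplier, applied to a fixed function, displays the Fourier transform of that function far from the origin. For $S^n$ the frequency $\xi$ appears at the point $in/(\pi\bar\xi)$. So Theorem~\ref{thm:weak} has a limiting form, which is an inequality for the Fourier transform. We prove that form by writing $h$ as a superposition of functions of $h$, all of which are Gaussians in the extremal case, and applying Beckner's inequality with a continuum of exponents. The extremizers are obtained from one function $h_0$ by translations, dilations and unimodular factors. We call them bubbles.

Such an argument can give the constant only up to a factor $1+o(1)$, and two further steps are needed. First, bubbles are exact critical points for finite $n$ as well, and the limiting second variation is nondegenerate. This gives the exact inequality near one bubble. Second, a general $h$ contains any number of bubbles of any sizes, and the errors have to be small compared with the distance from an extremal configuration. Here we use that $S^n$ admits an exact sweeping of mass inside a disc, so that bubbles with disjoint discs do not interact at all.

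Several ingredients have precedents. Superpositions of Gaussians were used for the lower bound in \cite{CDK}. Integrating one inequality over all heights is how Iwaniec's conjecture is obtained from the Burkholder--\v{S}ver\'ak function in \cite{BMS,Iw26}. The monotone change of variables in Lemma~\ref{lem:limit} is in the spirit of \cite{Barthe}, and the combination of compactness with a second variation follows \cite{BE}.

\subsection{Preliminaries}
Let $\mathfrak G$ be the set of Gaussians $ce^{-q(y)+v\cdot y}$ on $\R^2$, where $c\in\C$, $v\in\C^2$ and $q$ is a real positive definite quadratic form.

\begin{theorem}[Beckner \cite{Beckner}, Christ \cite{Christ}]\label{thm:BC}
Let $1<p_1<2$, let $q_1$ be the conjugate exponent, and let $A$ be the common value of $\|\widehat G\|_{q_1}/\|G\|_{p_1}$ for $0\ne G\in\mathfrak G$. There is $c=c(p_1)>0$ such that $\|\widehat f\|_{q_1}\le A-c\operatorname{dist}_{L^{p_1}}(f,\mathfrak G)^2$ whenever $\|f\|_{p_1}=1$.
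\end{theorem}

We now define the special functions used in the paper. Let $E(x):=(1-x/n)_+^{n-1}$, with $E(x):=e^{-x}$ if $n=\infty$, and let
\[G_\sigma(r):=\frac1\sigma E\Big(\frac r\sigma\Big),\qquad\Gamma_n(x):=\int_0^\infty E(s)s^{x-1}ds=\frac{n^x\Gamma(x)\Gamma(n)}{\Gamma(n+x)},\]
with $\Gamma_\infty=\Gamma$. Put
\begin{align*}
h_0(r)&:=a\int_0^1G_\sigma(r)\sigma^{a-1}d\sigma=a\int_1^\infty E(sr)s^{-a}ds,&H(\rho)&:=a\int_0^1E(\sigma\rho)\sigma^{a-1}d\sigma,\\
l_0(r)&:=\int_1^\infty G_\sigma(r)\sigma^{a-1}d\sigma=\int_0^1E(sr)s^{-a}ds,&L(\rho)&:=\int_1^\infty E(\sigma\rho)\sigma^{a-1}d\sigma,
\end{align*}
and $\lambda:=\rho H$, $W:=L/H$, $d\mu:=-W'd\rho$. Direct calculation gives $\int h_0=1$ and
\begin{equation}\label{eq:ids}
\begin{gathered}
h_0+al_0=a\Gamma_n(b)r^{-b},\qquad H+aL=a\Gamma_n(a)\rho^{-a},\\
-rh_0'=bh_0+aE,\qquad\lambda'=bH+aE,\qquad d\mu=a\Gamma_n(a)EH^{-2}\rho^{-a-1}d\rho.
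\end{gathered}
\end{equation}
Since $(1+\rho)^{-a}\lesssim H\le1$ and $a\Gamma_n(a)\sim1$, we have $\lambda\le\rho$ and
\begin{equation}\label{eq:mu}
d\mu\sim\rho^{-a-1}d\rho\ \text{ on }(0,1],\qquad d\mu\lesssim e^{-\rho/2}d\rho\ \text{ on }[1,\infty).
\end{equation}
The function $h_0$ decreases from $\infty$ to $0$ on $(0,n)$. Define $\Ups$ and $\Theta$ by
\begin{equation}\label{eq:UT}
\Ups(0)=0,\quad\Ups'(h_0(r))=2l_0(r)\ \ (0<r<n),\quad\Theta(x)=\int\min\{x,\lambda(\rho)\}^2d\mu(\rho).
\end{equation}
Then $\Ups$ is convex, $0\le\Ups'\le4$ and $\Theta'(\lambda(\rho))=2\rho L(\rho)$. We write $\Ups(z)=\Ups(|z|)$ for $z\in\C$. Integration by parts and the identity $\int G_\sigma G_\tau\,dr=\int E(\sigma\rho)E(\tau\rho)\,d\rho$ give
\begin{equation}\label{eq:Lambda}
\begin{split}
\Lambda:=\int\Ups(h_0)&=2\int l_0(bh_0+aE)\,dr=2\int L(bH+aE)\,d\rho\\
&=\int\Theta(\lambda)\frac{d\rho}{\rho^2}=\int\Big(\frac{\lambda^2}\rho+\int_0^\rho H^2\Big)d\mu,
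\end{split}
\end{equation}
and $\Lambda\sim1$. As $n\to\infty$, the functions $\Ups'$ and $l_0$ converge uniformly, $h_0$ converges in $L^1$, and $h_0,l_0,H,L$ converge with their derivatives on compact subsets of $(0,\infty)$. All of this is uniform in $a$.

\section{Proofs}

\subsection{The operator on discs}
Let $n<\infty$. The kernel of $T$ is $K(z)=\frac n{\pi|z|^2}(\bar z/z)^n$; see \cite[\S1]{CDK}. Define
\[\cF_ng(\xi):=\frac{Tg(z)}{K(z)},\qquad z=\frac{in}{\pi\bar\xi}.\]
Under this substitution $|K(z)|=\rho/n$, $|K(z)|^2dz=d\xi$, and the complement of $D(0,s)$ becomes $\{\rho<s\}$. The kernel of $\cF_n$ is
\begin{equation}\label{eq:exp}
e_n(\xi,w)=\frac{(1-\bar w/\bar z)^{n-1}}{(1-w/z)^{n+1}}=\sum_{j\ge0}\sum_{k<n}\binom{n+j}j\binom{n-1}k\Big(\frac wz\Big)^j\Big(-\frac{\bar w}{\bar z}\Big)^k
\end{equation}
for $|w|<|z|$. If $|w|\le|z|/2$, then
\begin{equation}\label{eq:en}
|e_n|\le4,\qquad|\nabla_we_n|\lesssim|\xi|,\qquad|e_n-e^{-2\pi i\xi\cdot w}|\lesssim\frac{|\xi||w|+|\xi|^2|w|^2}n.
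\end{equation}
The convergence to $e^{-2\pi i\xi\cdot w}$ also holds for derivatives in $w$, locally uniformly.

For a disc $D$ let $P_D:=T^{-1}\one_{D^c}T$, and let $P_s:=P_{D(0,s)}$. Then $TP_Dg=Tg$ off $D$, and $\|P_sg\|_2^2=\int_{\rho<s}|\cF_ng|^2$. On $L^2(D)$ the operator $P_D$ is a poly-Bergman projection. This is known (see \cite{KP}), but we prove what we need.

\begin{lemma}\label{lem:disc}
Let $D=D(y,s)$.
\begin{enumerate}[(a)]
\item $P_D$ maps $L^2(D)$ into itself. If $g$ is supported in $D(y,4s)$, then
\[|P_Dg(z)|\lesssim s\int\frac{|g(w)|\,dw}{1+\sqrt s|z-w|},\qquad\|P_Dg\|_2\le4\sqrt s\,\|g\|_1.\]
If $g$ is supported in $D$ and radial about $y$, then $|P_Dg|\le s\|g\|_1$.
\item $\cF_nG_\sigma=E(\sigma\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $D$ is the unit disc, so that $s=n^2/\pi$. Let $\mathsf P_k$ be the Legendre polynomials and let
\[q(z):=\frac1\pi\sum_{k<n}(2k+1)\mathsf P_k(1-2|z|^2)\one_D(z).\]
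Integration against $q$ evaluates $w^j\bar w^k$ at $0$ if $k<n$, so $Tq=K$ off $D$ by \eqref{eq:exp}. Moreover $\|q\|_2^2=n^2/\pi=\|K\one_{D^c}\|_2^2$. Since $T$ is unitary, $Tq=K\one_{D^c}$. The sum defining $q$ equals $n(\mathsf P_{n-1}-\mathsf P_n)(x)/(1-x)$ with $x=1-2|z|^2$, and Laplace's integral gives $|\mathsf P_{n-1}-\mathsf P_n|(x)\le2|z|$. Hence $|q(z)|\le\min\{n^2,n/|z|\}$.

For $|w|<1$ let $\phi(z)=(z-w)/(1-\bar wz)$ and $\chi=|\phi'|(\phi'/|\phi'|)^n$. The identity $(\phi(z)-\phi(z'))^2=\phi'(z)\phi'(z')(z-z')^2$ gives $\chi(z)\chi(z')K(\phi(z)-\phi(z'))=K(z-z')$. A change of variables shows that $q_w:=\chi(w)\,\bar\chi\cdot(q\circ\phi)$ satisfies $Tq_w=K(\cdot-w)$ off $D$ and $\|q_w\|_2=\|K(\cdot-w)\one_{D^c}\|_2$. Thus $Tq_w=K(\cdot-w)\one_{D^c}$, and $q_w(z)$ is the kernel of $P_D$ on $L^2(D)$. This proves the invariance and the first estimate. The second follows from \eqref{eq:en}.

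By \eqref{eq:exp}, $g\in L^2(D)$ lies in the null space of the orthogonal projection $P_D$ exactly when $\int gw^j\bar w^k=0$ for all $j\ge0$ and $k<n$. So on radial functions $P_D$ is the $n$th partial sum of the Legendre series, whose kernel is at most $n^2/\pi$ in modulus. This completes (a). It also shows that $g=(1-|w|^2)_+^{n-1}$ satisfies $P_Dg=g$, that is, $Tg=0$ on $D$. Off $D$, termwise integration of \eqref{eq:exp} gives $Tg=\frac\pi nK(z)(1-|z|^{-2})^{n-1}$. Rescaling gives (b).
\end{proof}

The bounds in (a) extend $P_s$, $s\le n$, to the unbounded function $h_0$. By (b), $\cF_nP_sh_0=H\one_{\{\rho<s\}}$ and $\cF_nl_0=L=WH$. Together with (a) this gives
\begin{equation}\label{eq:Ph}
\int P_\rho h_0\,d\mu(\rho)=l_0,\qquad|P_\rho h_0|\le\rho,\qquad|P_\rho h_0(y)|\lesssim\frac\rho{1+\sqrt\rho|y|}\quad(\rho\le1).
\end{equation}

\subsection{Bubbles}
For an integrable function $g=h_0+\delta$ put
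\[B:=\Ups(g)-\Ups(h_0)-2l_0\Re\delta.\]

\begin{lemma}\label{lem:B}
We have $\Ups(x)-\Ups'(0)x\gtrsim\min\{x,x^{17/16}\}$ and
\[B\gtrsim\frac{r|\delta|^2+|\Im\delta|^2}{|\delta|+h_0}\ \ (r\le1),\qquad B\gtrsim\frac{|\delta|^2\min\{1,|\delta|+h_0\}^{1/16}}{|\delta|+h_0}\ \ (r\ge1).\]
\end{lemma}

\begin{proof}
We have $l_0\sim(1+r)^{-b}$, $-l_0'\sim(1+r)^{-1-b}$ and $\Ups''(h_0)=2l_0'/h_0'$, and $r^{1/2}h_0$ is nonincreasing. Write
\begin{equation}\label{eq:Bsplit}
B=\int_{h_0}^{|g|}(\Ups'(x)-2l_0)\,dx+l_0\frac{\big|g-|g|\big|^2}{|g|}.
\end{equation}
For $r\le2$, \eqref{eq:ids} gives $-rh_0'\sim h_0$. So if $r\le1$, then $x\Ups''(x)\gtrsim r$ for $x/h_0(r)\in[2^{-1/2},2^{1/2}]$. By convexity, the integral in \eqref{eq:Bsplit} is $\gtrsim r(|g|-h_0)^2/(|g|+h_0)$. This proves the case $r\le1$.

For $r\ge\frac12$ we have $h_0\lesssim e^{-r/2}$, so $l_0,|l_0'|\gtrsim h_0^{1/32}$. H\"older's inequality and $|E'|\le E^{63/64}$ give $|h_0'|\lesssim h_0^{31/32}$ there. Hence the eigenvalues $\Ups''(x)$ and $\Ups'(x)/x$ of the Hessian of $\Ups$ are $\gtrsim x^{-15/16}$ for $x\le h_0(\frac12)$. This proves the case $r\ge1$, $|g|\le h_0(\frac12)$; for $r\ge n$ note that $2l_0\le\Ups'(0)$. If $r\ge1$ and $|g|\ge h_0(\frac12)$, then the integrand in \eqref{eq:Bsplit} is $\gtrsim1$ for $x\ge h_0(\frac34)$, so $B\gtrsim|g|\gtrsim|\delta|$. The bound for $\Ups$ follows by letting $r\to n$.
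\end{proof}

Fix a smooth radial $\omega$ with $\one_{\{r\le1\}}\le\omega\le\one_{\{r\le2\}}$. We say that $g$ is \emph{$\eps$-close} to $h_0$ if $\int B+|\int\delta\omega|^2\le\eps^2$, and that $g$ is \emph{balanced} if
\[\int\delta\omega=0,\qquad\int(\Re\delta)\,y\,\omega\,dy=0.\]
A \emph{bubble} with center $y_0$ and mass $m$ is a function $\zeta h_0(\pi|y-y_0|^2/m)$ with $|\zeta|=1$. Relative to it, the same two terms refer to $\bar\zeta g(y_0+\sqrt m\,\cdot)$. Let $\delta^0,\delta^1,\delta^2$ be the restrictions of $\delta$ to the sets $\{r\le1\}$, $\{r>1,|\delta|\le3h_0\}$ and $\{r>1,|\delta|>3h_0\}$.

\begin{lemma}\label{lem:apriori}
Let $g$ be $\eps$-close to $h_0$, where $\eps\le1$.
\begin{enumerate}[(a)]
\item We have $\int|\delta^1|^2h_0^{-15/16}\lesssim\eps^2$, $\|\delta^2\|_{L^1+L^{17/16}}\lesssim\eps^{32/17}$, $|\int\delta^0|\lesssim\eps$ and, for $x\le1$,
\[\int_{r\le x}\big(|y||\delta|+|\Im\delta|\big)\lesssim\eps\Big(\int_{r\le x}(|g|+h_0)\Big)^{1/2}\lesssim\eps.\]
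\item If $n<\infty$ and $|g|\le2h_0$ for $r\ge n/4$, then $\|P_s\delta\|_2^2\lesssim\eps^2(s^{3/4}+s^2)$ for $s\le n$.
\item If $\eps$ is small, there is a bubble with parameters within $O(\eps)$ of those of $h_0$, relative to which $g$ is balanced and $O(\sqrt\eps)$-close.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two bounds follow from Lemma~\ref{lem:B}, and the third follows from them and $|\int\delta\omega|\le\eps$. By \eqref{eq:Bsplit}, $\int_{r\le1}(|g|-\Re g)\lesssim\eps^2$, so $\int_{r\le1}|g|\lesssim1$. The last bound now follows from Lemma~\ref{lem:B} and the Cauchy--Schwarz inequality.

(b) By (a), $|\int\delta^0\phi|\lesssim\eps\|\phi\|_{C^1}$. So $|\cF_n\delta^0|\lesssim\eps(1+|\xi|)$ for $\rho<n$, by \eqref{eq:en}. Next, $\|\delta^1\|_1+\|\delta^1\|_2\lesssim\eps$. We use Lemma~\ref{lem:disc}(a) for $s\le1$ and $\|P_s\delta^1\|_2\le\|\delta^1\|_2$ for $s\ge1$. Finally, $\delta^2$ is supported in $D(0,4s)$, where interpolation gives $\|P_sf\|_2^2\lesssim s^{15/17}\|f\|_{17/16}^2$.

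(c) Regard the four real quantities in the definition of a balanced function as functions of $m$, $\arg\zeta$ and $y_0$. By (a), this map is within $O(\eps)$ in $C^2$ of the corresponding map for $g=h_0$. The latter is bounded in $C^2$ and vanishes at the standard parameters. Its differential there is diagonal, with entries $\int rh_0'\omega$ and $-\int h_0\omega$, of modulus $\sim1$. The inverse function theorem gives the bubble. Since
\begin{equation}\label{eq:intB}
\int B=\int\Ups(g)-2\Re\int l_0g+2\int l_0h_0-\Lambda
\end{equation}
and $\|g\|_{L^1+L^{17/16}}\lesssim1$, moving the parameters by $O(\eps)$ changes $\int B$ by $O(\eps)$.
\end{proof}

\subsection{The limiting problem}
In this subsection $n=\infty$. For $h\in L^1(\C)$ put
\[\cN(h):=\int\inf_{s>0}\Big(\frac{\lambda(\rho)^2}s+\int_{\pi|\xi|^2<s}|\widehat h|^2\Big)d\mu(\rho).\]

\begin{lemma}\label{lem:limit}
$\cN(h)\le\int\Ups(h)$.
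\end{lemma}

\begin{proof}
Let $h\ne0$. Define $u(y)\in(0,\infty]$ by $|h|=h_0(u)$ and put $f_\sigma:=\operatorname{sgn}(h)G_\sigma(u)$. Then $h=a\int_0^1f_\sigma\sigma^{a-1}d\sigma$ in $L^1$. For $0<\sigma<1<\tau$ let
\[d\Pi:=a(\sigma\tau)^{a-1}d\sigma\,d\tau,\qquad\alpha:=\frac{\tau-\sigma}{\tau+\sigma},\qquad X:=(\sigma+\tau)\int|f_\sigma f_\tau|=\frac1\ell\int e^{-u/\ell},\]
where $\ell=\sigma\tau/(\sigma+\tau)<1$. We have
\begin{equation}\label{eq:Urep}
\Ups(h_0(u))=\iint(1+\alpha)G_\sigma(u)G_\tau(u)\,d\Pi,
\end{equation}
because both sides vanish at infinity and have derivative $2h_0'l_0$. Put
\[N(\rho):=\iint\alpha Xe^{-(\sigma+\tau)\rho}d\Pi,\qquad N_0(\rho):=\iint\alpha e^{-(\sigma+\tau)\rho}d\Pi,\qquad J:=\frac N{N_0}.\]
Since $-N_0'=H'L-HL'=-H^2W'$, we have $N_0(\rho)=\int_\rho^\infty H^2d\mu$. We test the infimum with $s(\rho):=\int_0^\rho1/J$. By the Cauchy--Schwarz inequality and Fubini's theorem,
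\begin{equation}\label{eq:first}
\int\frac{\lambda^2}s\,d\mu\le\int\frac{\lambda^2}{\rho^2}\Big(\int_0^\rho J\Big)d\mu=\int JN_0\,d\rho=\iint\frac{\alpha X}{\sigma+\tau}\,d\Pi.
\end{equation}

The other term equals $\int W(\tilde\rho)|\widehat h|^2d\xi$, where $\tilde\rho:=s^{-1}(\pi|\xi|^2)$ and the integral is over $\pi|\xi|^2<s(\infty)$. Evaluate $H,L,W,J$ at $\tilde\rho$. The inequality $x^\alpha\le1-\alpha+\alpha x$ and the definition of $J$ give
\[\iint e^{-(\sigma+\tau)\tilde\rho}(X/J)^\alpha d\Pi\le\iint e^{-(\sigma+\tau)\tilde\rho}d\Pi=HL.\]
Since $L\widehat h=\iint\widehat f_\sigma e^{-\tau\tilde\rho}d\Pi$, the Cauchy--Schwarz inequality yields
\[W|\widehat h|^2\le\iint\frac{\psi^\alpha|\widehat f_\sigma|^2}{((\sigma+\tau)X)^\alpha}\,d\Pi,\qquad\psi:=(\sigma+\tau)e^{-(\sigma+\tau)\tilde\rho}J.\]
The function $\psi$ is a probability density in $\xi$, since $\tilde\rho$ carries $J\,d\xi$ to Lebesgue measure. Take $p_1=1+\sigma/\tau$ and $q_1=1+\tau/\sigma$, so that $2/p_1=1+\alpha$ and $2/q_1=1-\alpha$. Then $\|f_\sigma\|_{p_1}^{p_1}=X\|G_\sigma\|_{p_1}^{p_1}$ and $\|\widehat G_\sigma\|_{q_1}^{q_1}=1/(\sigma+\tau)$. By H\"older's inequality and Theorem~\ref{thm:BC},
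\begin{equation}\label{eq:second}
\int\frac{\psi^\alpha|\widehat f_\sigma|^2}{((\sigma+\tau)X)^\alpha}\,d\xi\le\frac{\|\widehat f_\sigma\|_{q_1}^2}{((\sigma+\tau)X)^\alpha}\le\frac X{\sigma+\tau}.
\end{equation}
Integrate this against $\Pi$, add \eqref{eq:first} and use \eqref{eq:Urep}.
\end{proof}

The proof shows that $\int\Ups(h)-\cN(h)$ dominates both the loss in \eqref{eq:first} and the $\Pi$-integral of the losses in \eqref{eq:second}. We use this in the next two lemmas.

\begin{lemma}\label{lem:stab}
For every $\eps_0>0$ there is $c_0>0$, independent of $a$, with the following property. If $\int\Ups(h)=\Lambda m>0$ and $\cN(h)\ge(1-c_0)\Lambda m$, then $h$ is $\eps_0$-close to a bubble of mass $m$.
\end{lemma}

\begin{proof}
By dilation we may assume $\int\Ups(h)=\Lambda$. Consider parameters $a_k\to a\in[0,\frac12]$ and functions $h_k$ with $\int\Ups(h_k)=\Lambda$ and $\cN(h_k)/\Lambda\to1$. We pass to subsequences, translate and multiply by unimodular constants freely. By \eqref{eq:intB}, it suffices to show that $h_k-h_0$, integrated against $l_0$ and against $\omega$, tends to $0$.

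By Lemma~\ref{lem:B}, $\|h_k\one_{\{|h_k|\le x\}}\|_{9/8}\to0$ as $x\to0$, uniformly in $k$. Also $l_0$ is bounded in $L^9\cap L^\infty$. For any $m>0$, the choice $s=\rho/m$ gives
\begin{equation}\label{eq:test}
\cN(h)\le m\int\frac{\lambda^2}\rho\,d\mu+\int W(m\rho)|\widehat h|^2d\xi.
\end{equation}
By \eqref{eq:mu} and the Hausdorff--Young inequality, the last term is a bounded quadratic form on $L^1+L^{9/8}$, uniformly in $a$.

\emph{Case $a=0$.} In the limit $\Lambda=2$, $\int\lambda^2\rho^{-1}d\mu=1$, $l_0=(1-e^{-r})/r$ and $W=\widehat l_0$, while $h_0$ becomes the Dirac mass. Moreover $\Ups(x)/x\to2$ uniformly for $x\ge\sqrt{a_k}$. So $h_k':=h_k\one_{\{|h_k|>\sqrt{a_k}\}}$ satisfies $\|h_k'\|_1\le1+o(1)$, and \eqref{eq:test} with $m=1$ gives $\langle l_0*h_k',h_k'\rangle\ge1-o(1)$. We can therefore arrange that $\int l_0h_k'\to1$. Since $l_0$ is strictly decreasing and $l_0(0)=1$, $h_k'$ tends to the Dirac mass, as required.

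\emph{Case $a>0$.} We use the notation of the previous proof. The images of the measures $\Ups(h_k)dy$ under $u_k$ converge weakly to a measure $\nu$ on $[0,\infty]$. The numbers $X_k$ and $N_k(\rho)$ are the integrals, against these images, of
\[\frac{e^{-u/\ell}}{\ell\,\Ups(h_0(u))}\quad\text{and}\quad\frac1{\Ups(h_0(u))}\iint(\tau-\sigma)G_\sigma(u)G_\tau(u)e^{-(\sigma+\tau)\rho}d\Pi.\]
Both functions are continuous on $[0,\infty]$. They vanish at $\infty$, since $\Ups(h_0)\ge h_0l_0$ by \eqref{eq:Urep}, and their values at $0$ are $0$ and $bL(\rho)/2$. Thus $X_k\to X$ and
\begin{equation}\label{eq:Nlim}
N_k(\rho)\to N(\rho)=\iint\alpha Xe^{-(\sigma+\tau)\rho}d\Pi+\frac b2\nu(\{0\})L(\rho).
\end{equation}
The loss in \eqref{eq:first} tends to $0$. By Fatou's lemma and the equality case of the Cauchy--Schwarz inequality, $N/N_0$ is a constant $m\ge0$, and $s_k(\rho)\to\rho/m$ if $m>0$.

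Suppose that $X\not\equiv0$. Then $X>0$ everywhere and $m>0$. Choose $(\sigma,\tau)$ for which the losses in \eqref{eq:second} tend to $0$. The densities $\psi_k$ converge pointwise, hence in $L^1$, to a multiple of $e^{-(\sigma+\tau)m\rho}$. Near equality in H\"older's inequality and uniform convexity show that $|\widehat f_{\sigma,k}|$ converges in $L^{q_1}$ to a positive multiple of $e^{-\sigma m\rho}$. By Theorem~\ref{thm:BC}, the distance from $f_{\sigma,k}$ to $\mathfrak G$ tends to $0$. So we can arrange that $f_{\sigma,k}\to G_\sigma(u_*+r/m)$ in $L^{p_1}$, and $u_*\ge0$ because $|f_{\sigma,k}|\le1/\sigma$. It follows that $X=me^{-u_*/\ell}$ for small $\ell$, and by analyticity for all $\ell<1$.

In either case $0\le X\le m$. By \eqref{eq:Nlim},
\[\frac b2\nu(\{0\})L=\iint\alpha(m-X)e^{-(\sigma+\tau)\rho}d\Pi\le mHL.\]
Letting $\rho\to\infty$ gives $\nu(\{0\})=0$, and then $X\equiv m$. So the $h_k$ are uniformly integrable. They converge in measure to $h_0(r/m)$ if $m>0$, and to $0$ if $m=0$. Hence the convergence holds in $L^1+L^{9/8}$. Now \eqref{eq:test} and \eqref{eq:Lambda} give $\Lambda\le m\Lambda$; if $m=0$, we use \eqref{eq:test} with an arbitrarily small parameter. Fatou's lemma gives $m\le1$. Thus $m=1$, as required.
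\end{proof}

Fix $a\in(0,\frac12]$. Let $\mathbb H$ be the real Hilbert space of pairs $\delta=(f,c)$, with $c\in\R$ and
\[\cI(\delta):=\int\frac{l_0'}{h_0'}(\Re f)^2+\frac{l_0}{h_0}(\Im f)^2<\infty,\]
normed by $(\cI+c^2)^{1/2}$. We regard $\delta$ as the distribution
\[\phi\mapsto\int\Re f\,(\phi-\phi(0)\omega)+i\int\Im f\,\phi+c\,\phi(0).\]
The Cauchy--Schwarz inequality gives $|\widehat\delta(\xi)|\lesssim(1+|\xi|)\|\delta\|_{\mathbb H}$. An integrable function $f$ corresponds to $c=\int\omega\Re f$. This functional is unbounded with respect to $\cI$, because $\int_{r<1}h_0'/l_0'=\infty$. Therefore $C_c^\infty(\C\setminus\{0\})$ is dense in $\mathbb H$. Let $U(\rho)$ be the circular mean of $\Re\widehat\delta$, and define the continuous forms
\[\cQ(\delta):=\int W|\widehat\delta|^2-\int\frac\lambda{\lambda'}U^2d\mu,\qquad\cH:=\cI-\cQ.\]

\begin{lemma}\label{lem:hess}
We have $\cH\ge0$. If $\cH(\delta)=0$ and $\delta$ satisfies the two balancing conditions, then $\delta=0$.
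\end{lemma}

\begin{proof}
Let $\delta=f\in C_c^\infty(\C\setminus\{0\})$ and $h=h_0+\eps f$. Replacing $s=\rho$ by $s=\rho+\eps\varpi$ changes the bracket in the definition of $\cN(h)$ by
\begin{equation}\label{eq:shift}
\int_\rho^{\rho+\eps\varpi}\Big(\big\langle|\widehat h|^2\big\rangle(x)-\frac{\lambda(\rho)^2}{x^2}\Big)dx=\eps^2\Big(2HU\varpi+\frac{\lambda\lambda'}{\rho^2}\varpi^2\Big)+o(\eps^2),
\end{equation}
where $\langle\cdot\rangle$ is the circular mean. The minimum of the last bracket over $\varpi$ is $-U^2\lambda/\lambda'$. Since $|\widehat f|\lesssim_fH$ and $\rho\lambda'\ge\lambda/2$, the infimum over $s$ is attained at $s=\rho(1+O_f(\eps))$, and the change is $O_f(\eps^2\lambda^2/\rho)$. Dominated convergence, \eqref{eq:Lambda} and $WH=\widehat l_0$ give
\[\int\Ups(h)-\cN(h)=\eps^2\cH(\delta)+o(\eps^2).\]

Write $f=-h_0'F_1+ih_0F_2$ with $F_1,F_2$ real. Then $f_\sigma=G_\sigma(1+\eps(F_1/\sigma+iF_2))+O(\eps^2)$. The tangent space to $\mathfrak G$ at $G_\sigma$ is $G_\sigma\mathcal P$, where $\mathcal P$ consists of the polynomials whose real and imaginary parts have degrees at most $2$ and $1$, respectively. Theorem~\ref{thm:BC}, \eqref{eq:second} and Fatou's lemma give, for each compact annulus $A\not\ni0$,
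\[\cH(\delta)\ge\iint c_A(\sigma,\tau)\operatorname{dist}_{L^{p_1}(A)}(F_1/\sigma+iF_2,\mathcal P)^2d\Pi\]
with $c_A>0$. By density and Fatou's lemma this holds on $\mathbb H$. So $\cH\ge0$, and if $\cH(\delta)=0$, then $F_1$ is quadratic and $F_2$ is affine. Also $F_1(0)=0$, since $\cI(\delta)<\infty$.

Real and imaginary parts, and different angular modes, are orthogonal for $\cH$. So each such component of $\delta$ is a null vector. Consider $-h_0'Y$ with $Y$ a harmonic quadratic form, and $ih_0Y$ with $Y$ a linear form. In both cases Hecke's identity for Gaussians and Plancherel's theorem give
\[\cH=\int Y^2(H'L'-WH'^2)\,d\xi=\int Y^2HH'W'\,d\xi,\]
which is positive unless $Y=0$. The function $-rh_0'$ has Fourier transform $\lambda'$, and $\cI=\cQ=\int\lambda'(\rho L)'d\rho$ for it, so it is a null vector. The radial real component of $\delta$ differs from a multiple of it by a multiple of the Dirac mass $(0,1)$. That multiple is zero, because $\cH(0,1)=\int(\lambda/\lambda'-\rho)\,d\mu>0$. Hence $\delta$ is a real linear combination of $rh_0'$, $ih_0$, $y_1h_0'$ and $y_2h_0'$. The balancing conditions force $\delta=0$.
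\end{proof}

\subsection{The exact inequality near one bubble}
From now on $n<\infty$. For a function $g$ supported in a disc $D$, put
\[\cC_g(\rho,D):=\lambda(\rho)^2\frac{|D|}{n^2}+\|P_Dg\|_2^2.\]
If $g=h_0+\delta$ is bounded and supported in $\{r\le n\}=D(0,n)$, then \eqref{eq:Lambda} and \eqref{eq:Ph} give the identity
\begin{equation}\label{eq:exact}
\int\cC_g(\rho,D(0,\rho))\,d\mu=\int\Ups(g)-\int B+\int\|P_\rho\delta\|_2^2\,d\mu.
\end{equation}

\begin{lemma}\label{lem:local}
There is an absolute constant $C_1\ge5$ with the following property. Let $n\ge C_1^3$. Let $g$ be bounded and balanced, with $|g|\le2h_0$ for $r\ge n/4$ and $\eps^2:=\int B\le C_1^{-6}$. Then there is a smooth $\varpi$, supported in $[1/C_1,C_1]$ and with $|\varpi|\le C_1$, such that
\[\int\cC_g\big(\rho,D(0,\rho+\eps\varpi(\rho))\big)\,d\mu\le\int\Ups(g)-\frac{\eps^2}{C_1}.\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $C_1\to\infty$. Then $n\to\infty$ and $0<\eps\to0$, and we may assume that $a$ converges. By Lemma~\ref{lem:apriori}(a), we may also assume that $\delta/\eps$ converges to a distribution $\delta_*$. The same lemma and \eqref{eq:en} show that $\cF_n(\delta^0+\delta^1)/\eps\to\widehat\delta_*$ locally uniformly, and that $\cF_n\delta^2/\eps\to0$ locally in $L^2$. Lemma~\ref{lem:apriori}(b), \eqref{eq:mu} and dominated convergence give
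\[\eps^{-2}\int\|P_\rho\delta\|_2^2\,d\mu\to\int W|\widehat\delta_*|^2.\]
The conclusion fails for $\varpi=0$, so this limit is at least $1$ by \eqref{eq:exact}. In particular $\delta_*\ne0$.

Suppose that $a\to0$. Then $\|\delta^1\|_1=o(\eps)$, and Lemma~\ref{lem:B} gives
\[\int\big(r|\delta^0|+|y||\Im\delta^0|\big)\lesssim\eps\Big(\int_{r\le1}r(|\delta|+h_0)\Big)^{1/2}=o(\eps).\]
Since $g$ is balanced, the moments of $\delta^0$ of orders $0$ and $1$ are $o(\eps)$ too. Taylor's formula gives $\delta_*=0$, a contradiction.

Suppose that $\lim a>0$. For $\phi\in C_c^\infty(\C\setminus\{0\})$, convexity and the second order expansion of $B$ in $\delta$ give
\[2\Re\int\bar\phi\,\frac\delta\eps\le\frac1{\eps^2}\int B+\int\Big(\frac{h_0'}{l_0'}(\Re\phi)^2+\frac{h_0}{l_0}(\Im\phi)^2\Big)+o(1).\]
So, away from $0$, $\delta_*$ is a function $f$ with $\cI\le1$. We have $\delta\to0$ locally in $L^1$ away from $0$, $\int\delta\omega=0$ and $\int_{r\le1}(|g|-\Re g)\to0$. Hence $\int_{r\le x}|g|\to\int_{r\le x}h_0$ for each $x\le1$. The last bound in Lemma~\ref{lem:apriori}(a), with $x\to0$, now shows that $\delta_*=(f,0)\in\mathbb H$.

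Any fixed $\varpi\in C_c^\infty(0,\infty)$ is eventually admissible. The expansion \eqref{eq:shift}, integrated against $\mu$, remains valid for $\cF_ng=H+\cF_n\delta$, by the local $L^2$ convergence. Thus
\[\int W|\widehat\delta_*|^2+\int\Big(2HU\varpi+\frac{\lambda\lambda'}{\rho^2}\varpi^2\Big)d\mu\ge1.\]
The infimum over $\varpi$ gives $\cQ(\delta_*)\ge1\ge\cI(\delta_*)$. This contradicts Lemma~\ref{lem:hess}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We choose positive parameters
\[\rho_0,\quad\eps_1,\quad\eta,\quad\theta,\quad\eps,\quad1/N,\quad\kappa,\quad1/n\]
in this order, each small enough in terms of the preceding ones and independently of $a$ and $h$. Here $N$ is an integer and $\rho_0<1/(2C_1)$. We write $o(1)$ for a quantity that can be made as small as we wish, once $\rho_0,\eps_1,\eta$ are fixed, by the choice of the later parameters. Given $\eps$, fix $\varphi\in C_c^\infty(\C)$ with
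\begin{equation}\label{eq:phi}
|\widehat\varphi|\le1+\eps,\qquad\int_{\rho>1}|\widehat\varphi|^2\le\eps,\qquad|1-\widehat\varphi(\xi)|\le\eps|\xi|\ \text{ for }\rho\le1.
\end{equation}
It is obtained by approximating, in the Schwartz space, a function whose Fourier transform is a smooth cutoff. Put $\varphi_s:=s\varphi(\sqrt s\,\cdot)$.

\smallskip\emph{Step 1: clusters.}
Let $h^\flat:=h\one_{\{|h|\le\eta\}}$ and start with $f=h-h^\flat$. Choose a disc of the largest radius $R$ on which $\int|f|\ge\kappa R^2$. It exists if $f\ne0$, since $\kappa<\eta$. The concentric disc of radius $2R$ carries mass at most $4\kappa R^2$. So there is an annulus of width $R/N$ between the two circles with mass at most $4\kappa R^2/N$. Let $w_Q$ be the restriction of $f$ to this annulus, let the \emph{cluster} $h_Q$ be its restriction to the disc inside the annulus, and put $R_Q:=R$. Remove both from $f$ and repeat.

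The radii are nonincreasing, and they tend to $0$ if the process does not stop. By Lebesgue's differentiation theorem the process exhausts $f$. By the continuity of $T$ on $L^2$ and Fatou's lemma, we may assume that
\[h=h^\flat+\sum_Q(h_Q+w_Q)\]
with finitely many clusters. The supports of $h_Q$ and $h_{Q'}$ are at distance at least $\max\{R_Q,R_{Q'}\}/N$. Define $m_Q$ by $\int\Ups(h_Q)=\Lambda m_Q$, computed for $n=\infty$. Lemma~\ref{lem:B} gives
\[m_Q\lesssim\|h_Q\|_1\sim\kappa R_Q^2\lesssim_\eta m_Q,\qquad\|w_Q\|_1\lesssim_\eta m_Q/N.\]

\smallskip\emph{Step 2: classification.}
Take $c_0$ from Lemma~\ref{lem:stab} with $\eps_0=\eps_1^3$. Call $Q$ \emph{bad} if $\cN(h_Q)<(1-c_0)\Lambda m_Q$, and \emph{good} otherwise. By \eqref{eq:intB}, a good $h_Q$ is $2\eps_0$-close to a bubble for our finite $n$ as well. Add to $h_Q$ the function $w_Q$ and the restriction of $h^\flat$ to the disc of area $3m_Q$ about the center of this bubble. The sum is $3\eps_0$-close to the bubble. By Lemma~\ref{lem:apriori}(c) it is balanced relative to a nearby bubble $\beta_Q$, to which $h_Q$ is $\eps_1$-close.

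For good $Q$ we redefine $m_Q$ as the mass of $\beta_Q$, which changes it by a factor at most $2$. Write $\beta_Q=\zeta_Qh_0(r_Q)$, where $r_Q=\pi|y-y_Q|^2/m_Q$, and put
\[l_Q:=\zeta_Ql_0(r_Q),\qquad\Delta_Q^\rho:=D(y_Q,\rho/m_Q).\]
These discs grow as $\rho$ decreases.

Order the good clusters by decreasing mass and define $\rho_Q\in[0,\rho_0]$ inductively. It is the largest $\rho\le\rho_0$ for which $\Delta_Q^\rho$ meets $\Delta_{Q'}^\rho$ for some earlier $Q'$ with $\rho_{Q'}<\rho$. We call one such $Q'$ the \emph{parent} of $Q$. If there is no such $\rho$, put $\rho_Q=0$. Call $Q$ \emph{selected} if it is good and $\rho_Q<\rho_0$. For distinct selected clusters,
\begin{equation}\label{eq:disj}
\Delta_Q^\rho\cap\Delta_{Q'}^\rho=\emptyset\qquad\text{if }\max\{\rho_Q,\rho_{Q'}\}<\rho\le\rho_0.
\end{equation}
In particular the \emph{cells} $\Delta_Q^{\rho_0}$ of the selected clusters are disjoint. Each cell contains the supports of $h_Q$, $w_Q$ and $\beta_Q$. Let $O$ be the complement of the union of the cells.

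Let $h':=h^\flat+\sum_{\rm sel}(h_Q+w_Q)$. For selected $Q$, let $g_Q$ be equal to $h'$ on
\[A_Q:=\{r_Q\le2\}\cup\{h_Q+w_Q\ne0\}\cup\{r_Q\le n,\ |h'|\le2|\beta_Q|\},\]
and to $\beta_Q$ elsewhere. For all other $Q$ let $g_Q:=h_Q$. In both cases $\|g_Q\|_1\lesssim_\eta m_Q$. With $v:=h'-\sum_{\rm sel}g_Q$ we have
\[h=\sum_Qg_Q+v+\sum_{\text{not sel}}w_Q.\]
The function $v$ vanishes on the sets $A_Q$ and satisfies $|v|\le2\eta$. On the rest of the cell of $Q$ we have $|v|\ge|\beta_Q|$. Put $V:=\int|v|^{5/4}$, so that $\int|v|^{17/16}\gtrsim\eta^{-3/16}V$. Lemma~\ref{lem:B} and $\Ups'(0)=2l_0(n)$ give
\begin{equation}\label{eq:input}
\int\Ups(h)\ge\sum_Q\int\Ups(g_Q)+2\Re\sum_{\rm sel}\int_{\Delta_Q^{\rho_0}}l_Q\bar v+2l_0(n)\int_O|v|+c\eta^{-3/16}V.
\end{equation}

\smallskip\emph{Step 3: the cost of each cluster.}
We attach to each cluster discs $D_Q^\rho=D(y_Q,s_Q(\rho))$, an interval $I_Q$ and a number $d_Q$. We abbreviate $\cC_Q:=\cC_{g_Q}(\rho,D_Q^\rho)$.

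Let $Q$ be selected. Then $g_Q$ is balanced relative to $\beta_Q$. It is also $2\eps_1$-close to $\beta_Q$, because $\Ups$ is Lipschitz and
\[\int_{A_Q}|g_Q-h_Q|\le\|w_Q\|_1+m_Q\Big(2\eta+\int\min\{\eta,2h_0\}\Big).\]
Let $\eps_Q^2$ be the value of $\int B$ after normalization. Lemma~\ref{lem:local} supplies discs with
\begin{equation}\label{eq:csel}
\int\cC_Q\,d\mu\le\int\Ups(g_Q)-\eps_Q^2m_Q/C_1.
\end{equation}
They equal $\Delta_Q^\rho$ for $\rho\le\rho_0$, lie in the cell for $\rho\ge\rho_0$, and satisfy $m_Qs_Q(\rho)\in[\rho/2,2\rho]$. Put $I_Q:=[\theta\rho_Q,\rho_Q]$ and $d_Q:=\rho_Q^bm_Q$.

For all other clusters put $I_Q:=[\theta,1/\theta]$ and $d_Q:=m_Q$. If $Q$ is good but not selected, take $D_Q^\rho:=\Delta_Q^\rho$. By \eqref{eq:exact} and Lemma~\ref{lem:apriori}(b),
\begin{equation}\label{eq:cgood}
\int\cC_Q\,d\mu\le\int\Ups(g_Q)+C\eps_1^2m_Q.
\end{equation}
If $Q$ is bad, let $y_Q$ be any point of the support of $h_Q$. For $\rho\in I_Q$, let $s_Q(\rho)$ be the least minimizer of the bracket in $\cN(h_Q)$ subject to $s\le1/(\theta m_Q)$. This constraint costs $O(\theta m_Q)$ in total. Comparison with $s=1/m_Q$ shows that $m_Qs_Q\sim_{\eta,\theta}1$. By \eqref{eq:en},
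\begin{equation}\label{eq:cbad}
\int_{I_Q}\cC_Q\,d\mu\le\int\Ups(g_Q)-c_0\Lambda m_Q/2.
\end{equation}

All errors will be measured against $V$ and
\[\cB:=\sum_{\rm sel}\eps_Q^2m_Q,\qquad\cD:=\sum_Qd_Q.\]
By \eqref{eq:mu}, $\int_{I_Q}\rho m_Q\,d\mu\lesssim d_Q$ for every $Q$.

\smallskip\emph{Step 4: one level.}
Fix $\rho\in(0,n)$. Call $Q$ \emph{active} if it is selected and $\rho>\rho_Q$, \emph{smoothed} if $\rho\in I_Q$, and \emph{present} in either case. The discs $D_Q^\rho$ of the active clusters are disjoint, by \eqref{eq:disj}.

Let $Z_Q$ be the support of $h_Q$, to which we add, if $Q$ is selected, the disc of radius $R_Q/(10N)$ about $y_Q$. Then $\|g_Q\one_{Z_Q^c}\|_1/m_Q$ is as small as we wish, by the choice of $N$ and $\kappa$. We claim that if $Q$ is smoothed and $Q'\ne Q$ is present, then
\begin{equation}\label{eq:sep}
\operatorname{dist}(Z_Q,Z_{Q'})\ge M\sqrt{\max\{m_Q,m_{Q'}\}/\rho},
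\end{equation}
where $M$ is as large as we wish, by the choice of $\kappa$ and $n$. Indeed, $y_Q$ lies within $O(\sqrt{m_Q})$ of the support of $h_Q$, so the distance is at least $\max\{R_Q,R_{Q'}\}/(2N)$. This suffices if $\rho\ge\theta$. If $\rho<\theta$, then both clusters are selected and $\rho_Q,\rho_{Q'}\le\rho/\theta$. By \eqref{eq:disj}, $|y_Q-y_{Q'}|^2\ge n^2\theta\max\{m_Q,m_{Q'}\}/(\pi\rho)$, which proves the claim.

Define $w$ by
\[h=\sum_{\rm active}g_Q+\sum_{\rm smoothed}g_Q\one_{Z_Q}+v\one_{\{|v|\le\rho\}}+w.\]
Thus $w$ consists of $v\one_{\{|v|>\rho\}}$, the $w_Q$ that are not selected, the parts $g_Q\one_{Z_Q^c}$ of the smoothed clusters, and the $g_Q$ that are not present. By \eqref{eq:mu},
\begin{equation}\label{eq:w}
\int\Big(\rho\|w\|_1+\|v\one_{\{|v|\le\rho\}}\|_2^2\Big)d\mu\le CV+o(1)\cD.
\end{equation}

Let $\tilde w$ be the good part of the Calder\'on--Zygmund decomposition of $w$ at height $\rho$, so that $|\tilde w|\le4\rho$ and $\|\tilde w\|_1\le\|w\|_1$. Let $\Omega_w$ be the union of its cubes, each dilated by the factor $n$. Since $|\nabla K(z)|\lesssim n^2|z|^{-3}$, the usual estimate gives
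\[|\Omega_w|\lesssim n^2\|w\|_1/\rho,\qquad\|T(w-\tilde w)\|_{L^1(\Omega_w^c)}\lesssim n\|w\|_1.\]

For smoothed $Q$ write $s=s_Q(\rho)$, $g=g_Q\one_{Z_Q}$ and $\tilde g_Q:=\varphi_s*g$. Both functions are supported within distance $C/\sqrt s$ of $y_Q$, with $C$ independent of $n$. Take $y_Q$ as the origin. By \eqref{eq:en} and \eqref{eq:phi}, $|\cF_n(g-\tilde g_Q)|\le2\eps|\xi|s^{-1/2}\|g\|_1$ for $\pi|\xi|^2<s$. Hence
\[\|T(g-\tilde g_Q)\|_{L^1(\C\setminus D_Q^\rho)}=n\int_{\pi|\xi|^2<s}\frac{|\cF_n(g-\tilde g_Q)|}{\pi|\xi|^2}\,d\xi=o(1)\,n\,m_Q.\]
The same two estimates and Lemma~\ref{lem:disc}(a) give
\begin{equation}\label{eq:sm}
\|\tilde g_Q\|_2^2\le\|P_{D_Q^\rho}g_Q\|_2^2+o(1)\rho m_Q.
\end{equation}

Now put
\begin{align*}
F_1&:=\sum_{\rm active}P_{D_Q^\rho}\beta_Q,&F_2&:=\sum_{\rm active}P_{D_Q^\rho}(g_Q-\beta_Q),\\
F_3&:=\sum_{\rm smoothed}\tilde g_Q,&F_4&:=\tilde w+v\one_{\{|v|\le\rho\}}.
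\end{align*}
Off $\Omega_w$ and the discs of the present clusters, $Th$ differs from $T(F_1+\dots+F_4)$ only by the errors just estimated in $L^1$. The function $\min\{|\cdot|,\lambda/n\}^2$ is Lipschitz with constant $2\lambda/n$, and $\lambda\le\rho$. Therefore
\begin{equation}\label{eq:level}
\begin{split}
\int\min\Big\{|Th|,\frac\lambda n\Big\}^2\le{}&\frac{\lambda^2}{n^2}\Big|\bigcup_{\rm present}D_Q^\rho\Big|+\|F_1+F_2+F_3+F_4\|_2^2\\
&+C\rho\|w\|_1+o(1)\sum_{\rm smoothed}\rho m_Q.
\end{split}
\end{equation}
The integral of the left side against $\mu$ is $n^{-2}\int\Theta(n|Th|)$. We integrate the right side.

\smallskip\emph{Step 5: overlaps.}
Let $Q$ be good with $\rho_Q>0$, and let $Q'$ be its parent. For $\rho\in[\rho_Q/8,\rho_Q/4]$ both clusters are present, with discs $\Delta_Q^\rho$ and $\Delta_{Q'}^\rho$. The second disc is at least as large as the first and contains $y_Q$, so it covers at least a quarter of the first. Parents come earlier in the order, so these savings add up. By \eqref{eq:ids} and \eqref{eq:mu},
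\begin{equation}\label{eq:overlap}
\int\frac{\lambda^2}{n^2}\Big(\sum_{\rm present}|D_Q^\rho|-\Big|\bigcup_{\rm present}D_Q^\rho\Big|\Big)d\mu\ge c_2\sum_{\rm good}\rho_Q^bm_Q
\end{equation}
with an absolute constant $c_2>0$.

\smallskip\emph{Step 6: the square.}
By Lemma~\ref{lem:disc}(a), the terms of $F_1+F_2$ that belong to different clusters have disjoint supports. So do the terms of $F_3$, by \eqref{eq:sep}. With \eqref{eq:sm} this gives
\[\int\big(\|F_1+F_2\|_2^2+\|F_3\|_2^2\big)d\mu\le\int\sum_{\rm present}\|P_{D_Q^\rho}g_Q\|_2^2\,d\mu+o(1)\cD.\]
If $F_3\ne0$, then $\rho\le1/\theta$. At each point of the support of $F_3$, at most one active $Q'$ contributes to $F_1+F_2$. By Lemma~\ref{lem:disc}(a) and \eqref{eq:sep}, its contribution is
\[\lesssim\frac\rho{m_{Q'}}\Big(\|g_{Q'}\one_{Z_{Q'}^c}\|_1+\frac{\|g_{Q'}\|_1}M\Big).\]
Since $\varphi$ was fixed before $N$ and $\kappa$, we get $\int|\langle F_1+F_2,F_3\rangle|\,d\mu=o(1)\cD$.

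We also have $\int(\|F_2\|_2^2+\|F_3\|_2^2)\,d\mu\le C(\cB+\cD)$ with an absolute $C$. For selected clusters this follows from \eqref{eq:sm}, Lemma~\ref{lem:apriori}(b) and $\|P_\rho h_0\|_2^2\le\rho$. For the others it follows from \eqref{eq:sm}, \eqref{eq:cgood} and \eqref{eq:cbad}. By \eqref{eq:w}, $\int\|F_4\|_2^2\,d\mu\le CV+o(1)\cD$. We estimate $\langle F_2+F_3,F_4\rangle$ by the Cauchy--Schwarz inequality.

It remains to treat $\langle F_1,F_4\rangle$. Since $|F_1|\le2\rho$, \eqref{eq:w} and \eqref{eq:mu} give
\[\Big|\int\langle F_1,F_4\rangle\,d\mu-\int l\bar v\Big|\le CV+o(1)\cD,\qquad l:=\int F_1\,d\mu.\]
At a point of $O$ only levels $\rho<\rho_0$ contribute to $l$, with at most one cluster at each level. By \eqref{eq:Ph},
\[|l|\le C\int_0^{\rho_0}\frac{\rho^{b-1}d\rho}{(n\sqrt{\rho/\rho_0})^b}\le C\rho_0^bn^{-b}\le l_0(n)\qquad\text{on }O,\]
because $l_0(n)=\Gamma_n(b)n^{-b}$ and $\rho_0$ is small.

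On the cell of $Q$, only $Q$ contributes at the levels $\rho>\rho_Q$. By \eqref{eq:Ph} we can write $l=l_Q+e_Q+e_Q'$ there. The term $e_Q$ comes from replacing $\Delta_Q^\rho$ by $D_Q^\rho$. This changes the weight $W$ by $O(\eps_Q)$ on a fixed compact interval, so $\|e_Q\|_2^2\lesssim\eps_Q^2m_Q$. The term $e_Q'$ comes from the levels $\rho\le\rho_Q$, where the term of $Q$ is missing and that of one other cluster $Q'$ may appear. By \eqref{eq:disj} the cell does not meet the interior of $\Delta_{Q'}^{\rho_Q}$, so $r_{Q'}\ge n^2/\rho_Q\ge r_Q$ on it. Hence \eqref{eq:Ph} gives
\[|e_Q'|\lesssim\int_0^{\rho_Q}\frac{\rho^{b-1}d\rho}{1+\sqrt{\rho\,r_Q}}\lesssim\frac{\rho_Q^b}{(1+\rho_Qr_Q)^{1/4}},\qquad\int|e_Q'|^5\lesssim\rho_Q^{5b-1}m_Q\le\rho_0d_Q.\]
Using $|e_Q'v|\le|e_Q'|^5+|v|^{5/4}$, we obtain
\[\Re\int l\bar v\le\Re\sum_{\rm sel}\int_{\Delta_Q^{\rho_0}}l_Q\bar v+l_0(n)\int_O|v|+C\sqrt{\cB V}+V+C\rho_0\sum_{\rm sel}d_Q.\]

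\smallskip\emph{Step 7: conclusion.}
Insert Steps 5 and 6 into the integral of \eqref{eq:level}, use \eqref{eq:csel}--\eqref{eq:cbad}, and subtract \eqref{eq:input}. The terms linear in $v$ and in $|v|$ cancel. Half of the gain \eqref{eq:overlap} absorbs $C\rho_0\sum_{\rm sel}d_Q$, since $\rho_0$ is small, together with the errors in \eqref{eq:cgood}, since there $\rho_Q=\rho_0$ and $\eps_1$ is small. We arrive at
\begin{align*}
\frac1{n^2}\int\Theta(n|Th|)-\int\Ups(h)\le{}&-c(\cB+\cD)-c\eta^{-3/16}V+CV+o(1)\cD\\
&+C\sqrt{(\cB+\cD)(V+o(1)\cD)},
\end{align*}
where $c,C>0$ depend only on $\rho_0$ and $\eps_1$. The right side is nonpositive if $\eta$, and then the later parameters, are small enough.
\end{proof}

Finally, we integrate over all heights.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:known}(a), only the upper bound is needed. The case $p=2$ is trivial, and by duality we may assume $1<p<2$. Put $f_0(r):=a\Gamma_n(b)r^{-b}$ and $u_0(\rho):=a\Gamma_n(a)\rho^b$. By \eqref{eq:ids}, $f_0=h_0+al_0$ and $u_0=\lambda+a\rho L$. Define
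\[\Psi_1(f_0(r)):=al_0(r)^2+\Ups(h_0(r)),\qquad\Psi_2(x):=\min_{t\ge0}\Big(\frac{(x-t)^2}a+\Theta(t)\Big).\]
Then $\Psi_1'(f_0)=2l_0$. At $t=\lambda(\rho)$, the derivative in $t$ of the last bracket is $2(u_0(\rho)-x)/a$, which increases with $\rho$. So for $x=u_0(\rho)$ the minimum is attained at $t=\lambda(\rho)$, and $\Psi_2'(u_0)=2\rho L$.

Let $f$ be bounded and compactly supported. Write $|f|=f_0(u)$ and put $h:=\operatorname{sgn}(f)h_0(u)$, so that $|f-h|=al_0(u)$. Taking $t=n|Th|$, and using Theorem~\ref{thm:weak} and the unitarity of $T$, we get
\[\frac1{n^2}\int\Psi_2(n|Tf|)\le\frac1a\|f-h\|_2^2+\int\Ups(h)=\int\Psi_1(|f|).\]
Apply this to $xf$ and integrate against $x^{-p-1}dx$ over $(0,\infty)$. After an integration by parts,
\[n^{p-2}\|Tf\|_p^p\int_0^\infty\Psi_2'(x)x^{-p}dx\le\|f\|_p^p\int_0^\infty\Psi_1'(x)x^{-p}dx.\]
Substitute $x=f_0(r)$ and $x=u_0(\rho)$, and recall that $b(p-1)=a<b$. This gives
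\begin{align*}
\int_0^\infty\Psi_1'(x)x^{-p}dx&=2b\,(a\Gamma_n(b))^{1-p}\int l_0r^{a-1}dr=\frac{2b\,(a\Gamma_n(b))^{1-p}\,\Gamma_n(a)}{b-a},\\
\int_0^\infty\Psi_2'(x)x^{-p}dx&=2b\,(a\Gamma_n(a))^{1-p}\int L\rho^{b-1}d\rho=\frac{2b\,(a\Gamma_n(a))^{1-p}\,\Gamma_n(b)}{b-a}.
\end{align*}
Therefore
\[\|S^n\|_{L^p\to L^p}\le n^{b-a}\frac{\Gamma_n(a)}{\Gamma_n(b)}=\frac{\Gamma(a)\Gamma(n+b)}{\Gamma(b)\Gamma(n+a)}=\gamma_n(p).\qedhere\]
\end{proof}

\section{Closing remarks}

\begin{remark}
The functions $\Theta$ and $\Ups$ make sense for every $n\ge2$, and the last proof does not use that $n$ is large. So the remaining cases of the conjecture would follow from a positive answer to this question: does Theorem~\ref{thm:weak} hold for all $n\ge2$?
\end{remark}

\begin{remark}
Carbonaro, Dragi\v{c}evi\'c and Kova\v{c} \cite{CDK} extended the lower bound and the conjecture to odd powers of the complex Riesz transform, that is, to half-integers $n$. The limiting problem is the same for them. However, the sum over $k$ in \eqref{eq:exp} no longer terminates, so we lose the invariance of $L^2(D)$ under $P_D$, on which Step~6 depends. Our proof does not cover these powers.
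\end{remark}

\end{document}
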